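\documentclass[11pt,reqno]{amsart}

\usepackage[a4paper,margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Lat}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\sG}{\mathsf G}
\newcommand{\sK}{\mathsf K}
\newcommand{\sL}{\mathsf L}
\newcommand{\sV}{\mathsf V}
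\newcommand{\sm}{\mathsf m}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sq}{\mathsf q}
\newcommand{\sfs}{\mathsf s}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}

\title[Prescribing particle paths for 2D Euler]
{Prescribing the Particle Paths of Two-Dimensional Euler Flows
with Bounded Vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q31, 35B60, 35B65, 76B03}
\keywords{two-dimensional Euler equations, Yudovich solutions,
exact realization, unique continuation}

\begin{document}

\begin{abstract}
We prove that finitely many particles in an unforced two-dimensional Euler
flow with bounded vorticity can be made to follow prescribed paths exactly.
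Given finitely many curves of Gevrey class $2$ on the torus, issuing from
distinct points, we construct a Yudovich solution that has all of them as
particle paths on a time interval around the initial time. No other curves
can be realized. In particular, particles can remain at rest for an interval
of time and then start to move, which is impossible for H\"older continuous
vorticity. Up to a rescaling of time, the initial vorticity is an arbitrarily
small $W^{2,1}$ perturbation of a steady state. The proof shows that a
microscopic vortex packet in a hyperbolic flow can emit any signal that is
holomorphic in a certain strip. Packets accumulating at a corner are then
tuned by a Newton iteration in complex time, each generation cancelling the
errors of the preceding ones.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The endpoint Lagrangian problem}

On the torus $\T^2=\R^2/(2\Z)^2$, the incompressible Euler equations read
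\begin{equation*}
 \partial_t\omega+u\cdot\nabla\omega=0,
 \qquad u=\nabla^\perp(-\Delta)^{-1}\omega,
 \qquad \omega|_{t=0}=\omega_0 .
\end{equation*}
If $\omega_0$ is bounded and has mean zero, there is a unique global bounded
solution \cite{Yudovich,MB}, which we call a \emph{Yudovich solution}. Its
velocity is log-Lipschitz and generates a unique measure-preserving flow
$\Phi$. The curves $t\mapsto\Phi(t,a)$ are the \emph{particle paths}.

Bounded vorticity is the end $p=\infty$ of the borderline scale $W^{2/p,p}$.
Much is known about the Eulerian behavior of this scale. It is not propagated
for $1<p<\infty$ \cite{BL}. At the two ends the vorticity keeps its
regularity \cite{Yudovich,CH,DJ}, but the velocity need not gain a full
derivative. This was shown in \cite{BL2,EM} for $p=\infty$, and by Ban, Guo
and Zhang \cite{BGZ} for $p=1$.

The strongest rigidity property of classical solutions, however, is
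Lagrangian. If the vorticity is H\"older continuous, every particle path is
analytic in time \cite{Gamblin,Serfati,Shnirelman,FZ,CVW}. An arbitrarily
short piece of a path then determines all of it. For Yudovich solutions,
Gamblin \cite{Gamblin} proved that the paths are Gevrey of order $3$, and
Sueur \cite{Sueur} extended this to bounded domains. Khesin, Misio\l ek and
Shnirelman \cite[Section~6.1]{KMS} ask whether they are analytic.

Behind this lies a question that a regularity estimate or a counterexample to
analyticity would leave open: \emph{which curves are particle paths?} The
paths might form a thin set of curves, or be quasi-analytic, and the rigidity
of classical flows would then survive in a weaker form. Flexibility is known
for very weak solutions \cite{Shnirelman97,DLS} and, approximately, for flows
driven by boundary controls \cite{GH}. Recent preprints prove nonuniqueness
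for unbounded vorticity \cite{Choi,Coiculescu,HQSZ}. We show that exact
flexibility occurs inside the uniqueness class, with no force and no control.

\subsection{Main realization results}

A curve is \emph{Gevrey of order $s$} on an interval if
$\sup|\gamma^{(k)}|\le C^k(k!)^s$ for some $C$ and all $k\ge1$.

\begin{theorem}[Exact realization of particle paths]\label{thm:main}
Let $m\ge1$. Let $\gamma_1,\dots,\gamma_m$ be curves in $\T^2$ that are
Gevrey of order $2$ near $t=0$, with distinct initial points. There exist a
Yudovich solution and $T>0$ such that
\begin{equation*}
 \Phi(t,\gamma_j(0))=\gamma_j(t)
 \qquad(|t|\le T,\ 1\le j\le m).
\end{equation*}
\end{theorem}

The hypothesis is necessary, by a short majorant argument that we include as
Proposition~\ref{prop:gevrey}. Thus, locally in time, the Euler equations
with bounded vorticity impose no relation at all between the motions of
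finitely many particles. Since $e^{-1/t}\mathbf 1_{t>0}$ is Gevrey of order
$2$, the following is a special case.

\begin{corollary}[Failure of unique continuation along paths]
\label{cor:rest}
Let $a_1,\dots,a_m\in\T^2$ be distinct and let $v_1,\dots,v_m\in\R^2$. There
exist a Yudovich solution and $T>0$ such that
\begin{equation*}
 \Phi(t,a_j)=a_j\quad(-T\le t\le0),
 \qquad
 \Phi(t,a_j)=a_j+e^{-1/t}v_j\quad(0<t\le T).
\end{equation*}
\end{corollary}

Theorem~\ref{thm:main} follows by scaling from a statement near one steady
state. Put $Q=(0,1)^2$.

\begin{theorem}[Realization near a steady state]\label{thm:local}
Let $a_1,\dots,a_m\in Q$ be distinct. There exist $T>0$ and a steady Yudovich
solution $\omega_*$, odd in each variable, with $|\omega_*|\le1$ and with
velocity vanishing near each $a_j$, such that the following holds. For every
$\alpha>0$ there is $\beta>0$ such that, whenever
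$\gamma_j:[-1,1]\to\R^2$ satisfy
\begin{equation}\label{eq:small-gevrey}
 \gamma_j(0)=a_j,\qquad \sup|\gamma_j^{(k)}|\le\beta^k(k!)^2\quad(k\ge1),
\end{equation}
there exists $h$, odd in each variable, with
\begin{equation*}
 \supp h\subset B_\alpha(0),\qquad
 \|h\|_{W^{2,1}(\T^2)}+\|h\|_{L^\infty}<\alpha,
\end{equation*}
such that the flow with initial vorticity $\omega_*+h$ satisfies
$\Phi(t,a_j)=\gamma_j(t)$ for $|t|\le T$ and all $j$.
\end{theorem}

A single particle can be steered for any length of time if the period is
allowed to be large.

\begin{corollary}[Realization of a whole curve]\label{cor:whole}
Let $\gamma:\R\to\R^2$ be Gevrey of some order $s<2$ on compact intervals.
For every bounded interval $I$ and every $\alpha>0$, there is a spatially
periodic Yudovich solution with $\|\omega\|_{L^\infty}\le\alpha$ that has
$\gamma|_I$ as a particle path.
\end{corollary}

\begin{remark}[Scope]
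Theorem~\ref{thm:main} is local in time, and its proof uses the periodic
setting. We do not obtain the analogue on $\R^2$ with decaying vorticity,
nor do we prescribe the velocity on an open set.
\end{remark}

\subsection{The endpoint mechanism and successive reductions}

The starting point is the symbol used in \cite{BGZ} to describe a small
vortex packet deformed by $A\in SL(2,\R)$:
\begin{equation*}
 m_A(\xi)=\frac{|\xi|^2}{|A^{-T}\xi|^2}.
\end{equation*}
There $A$ is fixed, and the point is that $m_A$ is not an $L^1$ multiplier.
We instead fix $\xi$ and vary $A$. As a function of the conformal class
$\zeta$ of $A$, which is a point of the upper half-plane, $m_A(\xi)$ is the
Poisson kernel. Hence the energy of a passive packet is a harmonic function
of $\zeta$, and its Reynolds stress is essentially a holomorphic one. The
shape of the packet selects this function freely.

In a hyperbolic flow of rate $S$ one has $\zeta(t)\approx ie^{2St}$, so the
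half-plane corresponds to the strip $|\Im t|<\pi/(4S)$. A packet can
therefore emit any small signal that is holomorphic in a slightly wider strip.
At distance $e^{-N}$ from a corner of the Bahouri--Chemin flow \cite{BC},
the rate is $S\approx2N/\pi$, and there is room for signals of size
$e^{-\kappa N}$. Sums over $N$ of such signals, with strips of width
comparable to $1/N$, are Gevrey functions of order $2$.

The difficulty is to make the realization exact. We first steer the particles
with fictitious multipoles placed at the corner, whose strengths are given by
feedback. We then replace these multipoles by true packets. The error is
smaller by a fixed power of $e^{-N}$, and is assigned to new multipoles. This
gain allows $N$ to increase only by a factor close to one. The error must
therefore be holomorphic in almost the whole strip above. We achieve this by
writing the complex-time flow as a pair of planar maps, which remain
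quasiconformal in that range.

Several ingredients are borrowed. Packets in moving affine coordinates are
used as in \cite{BGZ}, and their transient amplification is Orr's mechanism
\cite{Orr}. Imitating a force by the stress of small scales goes back to
\cite{Shnirelman97,DLS}. The Lagrangian equation is treated as a holomorphic
ODE, as in \cite{Serfati,Shnirelman}. Newton iteration with analytic
approximation in shrinking strips is classical; see \cite{Zehnder}.

\subsection{Proof architecture and parameter order}\label{sec:parameters}

The argument has four parts.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2.6em]
 \item Section~\ref{sec:prelim} sets up the complex Biot--Savart law and the
 steady background.
 \item Section~\ref{sec:affine} designs affine profiles with prescribed
 stress.
 \item Section~\ref{sec:packets} turns the profiles into packets that imitate
 given multipoles.
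 \item Section~\ref{sec:iteration} carries out the iteration and proves the
 main results.
\end{enumerate}
With $M=2m$, the parameters are chosen in the order
\begin{equation*}
 \omega_*\longrightarrow(k_1,k_2)\longrightarrow\kappa
 \longrightarrow(\Lambda,\eta)\longrightarrow T
 \longrightarrow N_0\longrightarrow\beta .
\end{equation*}
The packets of level $n\ge1$ use the quantities
\begin{equation}\label{eq:scales}
\begin{gathered}
 N=N_n=\Lambda^nN_0,\qquad E=e^N,\qquad
 \delta=E^{-k_1},\qquad \eps=\delta^{k_2},\qquad r=\eps^2,\\
 \sfs=\delta\eps^2r^4,\qquad \sq=E^{-2M}\sfs=E^{-\kappa}.
\end{gathered}
\end{equation}
We add a subscript when the level is not clear. Exponents $C$ in $E^C$ and
$\delta^{-C}$ are always absolute constants. The numbers $k_1\ge4M+8$ and
$k_2$ are large compared with all these exponents. Then
\eqref{eq:scales} defines $\kappa$, and we set
\begin{equation*}
 \Lambda=1+\frac1{2\kappa},\qquad \eta=\frac{\Lambda-1}{100}\le\frac1{100M}.
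\end{equation*}
Next $T\le\eta/100$ is small, and $N_0$ is large. Constants written $C_*$
depend only on the points $a_j$ and on $\omega_*$. Other constants $c,C$ may
depend on everything chosen before $N_0$. They are absorbed into powers of
$E$ without comment.

\section{Preliminaries and background geometry}\label{sec:prelim}

\subsection{Conventions}

We take $\nabla^\perp=(\partial_2,-\partial_1)$ and
$\curl u=\partial_1u_2-\partial_2u_1$. A vorticity on $Q$ is identified with
its periodic extension that is odd in each variable. Its velocity is tangent
to $\partial Q$, and the flow commutes with the two reflections.

Times and positions will be complex. A holomorphic map is \emph{real} if it
commutes with complex conjugation. For $X\in\C^2$ put
\begin{equation*}
 z(X)=X_1+iX_2,\qquad w(X)=X_1-iX_2,\qquad \tilde X=(X_1,-X_2).
\end{equation*}
A holomorphic function $f(\lambda)$ defines a vector field $[f]$ by
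$w([f](X))=f(z(X))$ and $z([f](X))=f(w(X))$. Near the horizontal axis,
\begin{equation}\label{eq:axis}
 [f](X)=\bigl(f(X_1)+O(X_2^2),\ -X_2f'(X_1)+O(X_2^3)\bigr).
\end{equation}
The planar Biot--Savart kernel extends to $\C^2$ as
\begin{equation*}
 K(X)=\frac{(-X_2,X_1)}{2\pi z(X)w(X)},\qquad
 w(K)=\frac1{2\pi iz},\qquad z(K)=-\frac1{2\pi iw}.
\end{equation*}

\subsection{Biot--Savart estimates}

Let $\mathfrak z$ be the Weierstrass zeta function of the lattice
$\Lat=2\Z+2i\Z$, and let $\wp=-\mathfrak z'$. Put
\begin{gather*}
 Z(\lambda,\mu)=\mathfrak z(\lambda-\mu)+\mathfrak z(\lambda+\mu),\qquad
 \sG(\lambda,X')=\frac{Z(\lambda,z(X'))-Z(\lambda,w(X'))}{2\pi i},\\
 \sK(X,X')=[\sG(\cdot,X')](X).
\end{gather*}
For $x'\in Q$, the function $\sG(\cdot,x')$ is odd and elliptic. It has simple
poles at the four reflections of $x'$, with residues $\pm1/(2\pi i)$. Hence
the velocity of a vorticity $g$ on $Q$ is $\int_Q\sK(x,x')g(x')\dd x'$. We
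write
\begin{equation}\label{eq:K-split}
 \sK(X,X')=K(X-X')-K(X-\tilde X')+\sK^{\rm reg}(X,X').
\end{equation}

Define $\phi_k$ by $Z(\lambda,\mu)=\pi\sum_{k\ge0}\phi_k(\lambda)\mu^{2k}$.
For $|\lambda|\le2$, Cauchy's estimate gives
\begin{equation}\label{eq:phi}
 |\phi_k(\lambda)|\le Cd^{-1}(2/d)^{2k},\qquad d=\dist(\lambda,\Lat).
\end{equation}
The \emph{multipole field} of strength $q\in\C^M$ is
$\sV(X)q=\sum_{k=1}^Mq_k[\phi_k](X)$.

\begin{lemma}[Independence of the multipoles]\label{lem:rank}
The map $q\mapsto(\sV(a_j)q)_{j=1}^m$ is an isomorphism from $\C^M$ onto
$(\C^2)^m$.
\end{lemma}

\begin{proof}
The matrix is real and square, so it suffices to prove injectivity for real
$q$. For $k\ge1$, $\phi_k$ is a nonzero real multiple of $\wp^{(2k-1)}$.
Thus it equals $\wp'$ times a real polynomial in $\wp$ of exact degree $k-1$.
So $\sum q_k\phi_k=\wp'P(\wp)$, where $P$ is real, $\deg P<2m$, and $P=0$
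only if $q=0$. The function $\wp$ maps $Q$ conformally onto a half-plane
bounded by $\R$. If $\sV(a_j)q=0$ for all $j$, then $P$ vanishes at the
numbers $\wp(z(a_j))$ and at their conjugates. These are $2m$ distinct
points, so $P=0$.
\end{proof}

\begin{lemma}[Self-induced velocity in complex coordinates]\label{lem:self}
Let $D\subset\R^2$ be a closed disc or square centered at a point of modulus
at most $\sL$, where $\sL\ge4$. Let $g\in C^{1/2}$ be supported in its
interior, and let $B\in\C^{2\times2}$. Assume that $\operatorname{diam}D$,
$\|g\|_{C^{1/2}}$ and $|B|$ are less than $\sL$, and that
\begin{equation*}
 |z(Bd)|,\ |w(Bd)|>|d|/\sL\qquad(0\ne d\in\R^2).
\end{equation*}
For $Y:D\to\C^2$ with $\|Y-\id\|_{C^{1,1/2}}<\sL^{-3}$, put
\begin{equation*}
 \cW(B,Y)(a)=\int_DK\bigl(B(Y(a)-Y(a'))\bigr)g(a')\dd a'.
\end{equation*}
Then $\|\cW\|_{C^{1,1/2}(D)}\le\sL^C$ with $C$ absolute, and $\cW$ is
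holomorphic in $(B,Y)$.
\end{lemma}

\begin{proof}
The map $\mathsf z=z(BY):D\to\C$ satisfies
$|\mathsf z(a)-\mathsf z(a')|\ge|a-a'|/(2\sL)$. It is therefore a
diffeomorphism onto its image, and
\begin{equation*}
 w(\cW)(a)=\frac1{2\pi i}\int_\C\frac{\tilde g(\mu)}{\mathsf z(a)-\mu}
 \dd^2\mu,\qquad
 \tilde g=\frac g{|\det D\mathsf z|}\circ\mathsf z^{-1}.
\end{equation*}
Here $\tilde g$ is extended by zero. Its $C^{1/2}$ norm and the diameter of
its support are at most $\sL^C$. The Cauchy transform maps $C^{1/2}$ functions
supported in the unit disc boundedly into $C^{1,1/2}(\C)$
\cite[Chapter~4]{AIM}. Rescaling and composing with $\mathsf z$ gives the
bound for $w(\cW)$. For $z(\cW)$, use the map $w(BY)$.

For fixed $a$, the integral is holomorphic in $(B,Y)$. A locally bounded map
into a Banach space is holomorphic if it is holomorphic against a separating
family of functionals \cite{AN}. This gives the last assertion.
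\end{proof}

\subsection{A steady background with a corner and a stagnant core}

Let $\bar u$ be the velocity of the constant vorticity $-1$ on $Q$. It is real
analytic in $Q$.

\begin{proposition}[The background]\label{prop:background}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
 \item There is a real holomorphic function $\bar p$ on $\{|\lambda|<1\}$
 such that, in $Q$ near the origin,
 \begin{equation}\label{eq:corner}
  \bar u(X)=(X_2,0)
  +\Bigl[\frac2\pi\lambda\log\lambda+\lambda\bar p(\lambda)\Bigr](X).
 \end{equation}
 \item There is $g_*\in C^{1/2}$, compactly supported in $Q$, with
 $0\le g_*\le1$, such that $\omega_*=-1+g_*$ is steady and its velocity $u_*$
 vanishes near every $a_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
The stream function of $\bar u$ satisfies $\Delta\bar\psi=1$ in $Q$ and
vanishes on $\partial Q$. The function
$\bar\psi-x_2^2/2-\pi^{-1}\Im(z^2\log z)$ is bounded and harmonic, and
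vanishes on both axes. By reflection it equals $\Im P(z^2)$ for $|z|<1$, with
$P$ real holomorphic. Since $\nabla^\perp\Im\Theta(z)=[\Theta']$ for real
$\Theta$, this proves (i).

For (ii) we use a dead-core construction, as in \cite{BSS}. For $\theta>0$
let $f(s)=\min\{1,\sqrt{(s+2\theta)_+/\theta}\}$. As $f$ is nondecreasing,
convex minimization gives a solution of $\Delta\psi=f(\psi)$ in $H^1_0(Q)$,
and the comparison principle holds. The odd extension of $\psi$ is $C^1$, and
$-2\theta\le\psi\le0$ in $Q$. On a disc $B_{\sqrt{32\theta}}(x_0)\subset Q$,
the function
\begin{equation*}
 \varphi(x)=-2\theta+\frac{|x-x_0|^4}{512\,\theta}
\end{equation*}
vanishes on the boundary and satisfies
$\Delta\varphi=|x-x_0|^2/(32\theta)\le f(\varphi)$. Hence
$\psi(x_0)=-2\theta$. For small $\theta$, therefore, $\psi$ is constant near
each $a_j$. The vorticity $-f(\psi)$ is a function of its stream function, so
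it is steady. Take $g_*=1-f(\psi)$.
\end{proof}

We use \eqref{eq:corner} to continue $\bar u$ to small $X$ with
$\Re z,\Re w>0$. For every odd solution the region $Q$ is invariant, so the
constant $-1$ never moves. This is why the corner itself will produce no
errors.

Fix a closed square $D_0\subset Q$ whose interior contains $\supp g_*$; note
that $a_j\in\supp g_*$. Let $\cU$ be the $\rho_0$-neighborhood of $D_0$ in
$\C^2$. We take $\rho_0$ so small that $\bar u$, $\sV$ and
$\sK(X,X')-K(X-X')$ are bounded and holomorphic on a larger neighborhood, and
that $\sG(\lambda,X')$ is bounded and holomorphic for $|\lambda|<\rho_0$ and
$X'\in\cU$. For $Y$ close to the identity in $C^{1,1/2}(D_0;\C^2)$, define
\begin{equation*}
 \cA(Y)(a)=\bar u(Y(a))+\int\sK(Y(a),Y(a'))g_*(a')\dd a'.
\end{equation*}

\begin{lemma}[Response of the core]\label{lem:core}
Let $\Sigma\subset\{|t|<4T\}$ be an open rectangle centered at $0$. Let $e$ be
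a holomorphic vector field on $\Sigma\times\cU$ with $|e|\le1$. The problem
\begin{equation}\label{eq:core}
 \dot Y=\cA(Y)+e(t,Y),\qquad Y(0)=\id,
\end{equation}
has a unique holomorphic solution $Y_0[e]$ on $\Sigma$ close to the identity.
The function
\begin{equation*}
 f_0[e](t,\lambda)=\int\sG\bigl(\lambda,Y_0[e](t,a)\bigr)g_*(a)\dd a
\end{equation*}
is odd in $\lambda$ and bounded by $C_*$ for $|\lambda|<\rho_0$. The maps
$e\mapsto Y_0[e]$, $\cA(Y_0[e])$, $f_0[e]$ are Lipschitz with constant $C_*T$
for the supremum norm of $e$. Finally, $\cA(Y_0[0])(a_j)=0$ on $\Sigma$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:self} with $B=I$, the right side of \eqref{eq:core} is
bounded and holomorphic on a fixed ball about the identity. By Cauchy's
estimate it is Lipschitz on a smaller ball. For small $T$, Picard iteration
gives existence, uniqueness and the Lipschitz bounds. For $e=0$ and real $t$,
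the solution is the flow of $u_*$, which fixes $a_j$. The last assertion
follows by analytic continuation.
\end{proof}

\section{The affine signal generator}\label{sec:affine}

Put $S_n=2N_n/\pi$ and $T_n=T+\sum_{k>n}N_k^{-1/4}\le2T$. We work on the
decreasing rectangles
\begin{equation*}
 \Sigma_n=\Bigl\{|\Re t|<T_n,\quad
 |\Im t|<\Lambda^{-1/2}\frac\pi{4S_n}\Bigr\}.
\end{equation*}
The half-height of $\Sigma_{n-1}$ is $\Lambda^{1/2}\pi/(4S_n)$. Thus the
critical value $\pi/(4S_n)$ lies strictly between the half-heights of
$\Sigma_n$ and $\Sigma_{n-1}$.

In this section and the next we fix $n\ge1$ and an \emph{environment of level
$n$}. This is a pair $(v,q)$ of the following form. The ambient field is
\begin{equation}\label{eq:environment}
 v(t,X)=(X_2,0)+[U(t,\cdot)](X),\qquad
 U(t,\lambda)=\frac2\pi\lambda\log\lambda+\lambda p(t,\lambda),
\end{equation}
where $p$ is real holomorphic on
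$\Sigma_{n-1}\times\{|\lambda|<E^{-1+2\eta}\}$ and $|p|\le C_*$. The signal
$q:\Sigma_{n-1}\to\C^M$ is real holomorphic, with $|q|\le\sq$. Primes on $U$
denote derivatives in $\lambda$.

\subsection{Reference trajectories}

By \eqref{eq:axis}, the horizontal axis is invariant under $v$. For
$1\le l\le M$, let
\begin{equation*}
 \dot\xi_l=U(t,\xi_l),\qquad \xi_l(0)=e^{-N-l}.
\end{equation*}
When one trajectory is considered, we drop $l$ and write $S=-U'(t,\xi)$.

\begin{lemma}[Geometry in complex time]\label{lem:reference}
The trajectories exist on $\Sigma_{n-1}$, and the following hold there.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
 \item $E^{-1-\eta}\le|\xi_l|\le E^{-1+\eta}$, $|\arg\xi_l|\le\pi/3$, and
 $|\log(\xi_l/\xi_{l'})+l-l'|\le1/100$.
 \item $|S-S_n|\le2\eta S_n$ and $|U/\xi+S|+|\xi U''|\le C$.
 \item The equation $\dot B=\nabla v(t,(\xi,0))B$ has a real solution
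 \begin{equation*}
  B=\begin{pmatrix}b&\vartheta/b\\0&1/b\end{pmatrix},\qquad
  b(0)=1,\quad |b|^{\pm2}\le E^{1/2},\quad |\vartheta|\le C/N.
 \end{equation*}
 \item Write $\zeta=b^{-2}(\vartheta+i)=e^\sigma$. Then
 $|\dot\sigma-2S_n|\le5\eta S_n$, and $\Im\sigma=\pi/2+O(1/N)$ for real $t$.
\end{enumerate}
On the smaller rectangle $\Sigma_n$ we have $c\le\arg\zeta\le\pi-c$ and
\begin{equation}\label{eq:qc}
 z(Bd)=b(d_1+\zeta d_2),\qquad
 |z(Bd)|,\ |w(Bd)|\ge|d|/E\qquad(d\in\R^2).
\end{equation}
\end{lemma}

\begin{proof}
The function $L=-\log\xi$ solves $\dot L=\frac2\pi L-p(t,e^{-L})$. On the disc
$|L-N|\le\eta N$, the right side differs from $S_n$ by at most $2\eta S_n$,
and is $1$-Lipschitz in $L$ by Cauchy's estimate for $p$. Since
$T\le\eta/100$, the solution stays in this disc. It is real for real $t$, so
$|\Im L|\le(1+2\eta)\Lambda^{1/2}\pi/4\le\pi/3$. Gronwall's inequality gives
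the last bound in (i). Part (ii) follows from \eqref{eq:environment}.

By \eqref{eq:axis},
$\nabla v(t,(\xi,0))=\bigl(\begin{smallmatrix}-S&1\\0&S\end{smallmatrix}\bigr)$.
So we need $\dot b=-Sb$ and $\dot\vartheta=-2S\vartheta+1$. Choose the
solution $\vartheta$ that vanishes at the left end of the real segment of
$\Sigma_{n-1}$. On that segment $0\le\vartheta\le C/N$. Vertical segments have
length $O(1/N)$ and $|S|\le CN$, so $|\vartheta|\le C/N$ everywhere. In
particular $\dot\vartheta=O(1)$. Now (iv) follows from
$\sigma=2\int_0^tS+\log(i+\vartheta)$.

On $\Sigma_n$ this gives
$|\Im\sigma-\pi/2|\le(1+3\eta)\Lambda^{-1/2}\pi/2<\pi/2$. Hence
\begin{equation*}
 |d_1+\zeta d_2|\ge c\max\{|d_1|,|\zeta||d_2|\}\ge cE^{-1/2}|d|.
\end{equation*}
The bound for $w$ follows from $w(B(t)d)=\overline{z(B(\bar t)d)}$.
\end{proof}

We next specify the moments that the packets should have.

\begin{lemma}[Target moments]\label{lem:targets}
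There are real holomorphic functions $\sfp_l,\sm_l$ on $\Sigma_{n-1}$,
$1\le l\le M$, such that
\begin{gather}
 \dot\sfp_l=\bigl(U/\xi_l-U'\bigr)\sfp_l-\xi_lU''\sm_l,\qquad \sfp_l(0)=0,
 \label{eq:target-ode}\\
 \sum_{l=1}^M2k\,\xi_l^{2k-2}\bigl(\sfp_l+(2k-1)\sm_l\bigr)=q_k
 \qquad(1\le k\le M),\label{eq:target-match}\\
 |\sfp_l|+|\sm_l|\le CE^{(1+\eta)(2M-2)}\sq .\label{eq:target-bound}
\end{gather}
In \eqref{eq:target-ode}, $U$ and its derivatives are evaluated at
$(t,\xi_l)$.
\end{lemma}

\begin{proof}
Divide \eqref{eq:target-match} by $\xi_1^{2k-2}$. By
Lemma~\ref{lem:reference}(i), the Vandermonde matrix with entries
$(\xi_l/\xi_1)^{2k-2}$ is bounded and has bounded inverse. So $\sm$ is a
linear function of $\sfp$ and of $(q_k\xi_1^{2-2k})_k$, with bounded
holomorphic coefficients. Substituting in \eqref{eq:target-ode} gives a linear
system for $\sfp$ with bounded coefficients.
\end{proof}

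\subsection{Profiles with prescribed stress}

Fix $l$ and drop it from the notation. The self-interaction of a profile $g$
will be measured by
\begin{equation*}
 F_g(\zeta)=\iint\mathsf k_\zeta(a-a')g(a)g(a')\dd a\dd a',\qquad
 \mathsf k_\zeta(d)=\frac{d_2}{d_1+\zeta d_2}.
\end{equation*}

\begin{proposition}[Prescribing the stress]\label{prop:profile}
There is a real-valued $g\in C_c^\infty(B_{3/\delta})$ with
$\|g\|_{L^1}\le C$ and $\|g\|_{C^2}\le C\delta^{-4}$ that has the following
properties. All its moments of order at most two vanish, except that
\begin{equation}\label{eq:initial-moment}
 \eps r^4\int a_1a_2\,g(a)\dd a=\sm(0).
\end{equation}
Moreover,
\begin{equation}\label{eq:stress}
 \bigl|\eps^2r^4F_g(\zeta(t))-2\pi i\,b(t)^2\dot\sm(t)\bigr|
 \le E^C\delta\sfs\qquad(t\in\Sigma_n).
\end{equation}
\end{proposition}

\begin{proof}
Let $\Sigma'$ be the rectangle with half-length $T_{n-1}-1/N$ and half-height
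$\Lambda^{1/4}\pi/(4S_n)$. By \eqref{eq:target-bound} and Cauchy's estimate,
the function $\Gamma=\pi i\,b^2\dot\sm/\sfs$ satisfies $|\Gamma|\le E$ on
$\Sigma'$.

\medskip
\noindent\emph{Step 1: A Cauchy representation.}
We construct a real-valued $H\in C_c^\infty(-E,E)$ with $\int H=0$,
$\|H\|_{C^2}\le E^4$ and
\begin{equation}\label{eq:cauchy}
 \Bigl|\int_\R\frac{H(x)}{\zeta(t)-x}\dd x-\Gamma(t)\Bigr|\le e^{-N^{5/4}}
 \qquad(t\in\Sigma_n).
\end{equation}
Since $\Re\dot\sigma>0$ on the convex set $\Sigma'$, the map $\sigma$ is
injective there. Let $[L_-,L_+]$ be the range of $\Re\sigma$ on $[-T_n,T_n]$,
and put $J=N^{2/3}$. Note that $|L_\pm|+5J<N$.

Take real $s$ with $|s|\le T_{n-1}-3/N$. By Rouch\'e's theorem and
Lemma~\ref{lem:reference}(iv), $\sigma(\Sigma')$ contains the disc about
$\sigma(s)$ of radius $(1-3\eta)\Lambda^{1/4}\pi/2>\pi/2$. Also
$T_{n-1}-T_n=N^{-1/4}$, and $S_nN^{-1/4}$ is much larger than $J$. Hence
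$\sigma(\Sigma')$ contains a $c$-neighborhood of
\begin{equation*}
 \Pi=\{L_--4J\le\Re\sigma\le L_++4J,\quad 0\le\Im\sigma\le\pi\}.
\end{equation*}
Regard $\Gamma$ as a function of $\sigma$ on this neighborhood, and put
\begin{equation*}
 \Xi(e^\sigma)=\chi(\sigma)\Gamma,\qquad
 \chi(\sigma)=\pi^{-1/2}\int_{L_--J}^{L_++J}e^{-(\sigma-s)^2}\dd s .
\end{equation*}
On this neighborhood $|\chi|\le C$. We have $|\chi-1|\le Ce^{-J^2/2}$ on
$\sigma(\Sigma_n)$, and $|\chi|\le Ce^{-J^2}$ when
$\Re\sigma\notin[L_--2J,L_++2J]$.

The function $\Xi$ is holomorphic near the half-annulus $e^\Pi$. Let $I$ be
the real part of its boundary. Apply Cauchy's formula at $\zeta=\zeta(t)$,
$t\in\Sigma_n$, and at the exterior point $\bar\zeta$. Adding the first
identity to the conjugate of the second gives
\begin{equation*}
 \Xi(\zeta)=\frac1\pi\int_I\frac{\Im\Xi(x)}{x-\zeta}\dd x+O(E^Ce^{-J^2}),
\end{equation*}
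where the error comes from the two arcs. Cauchy's theorem similarly gives
$\int_I\Xi\dd x=O(E^Ce^{-J^2})$. Multiply $-\pi^{-1}\Im\Xi$ by a smooth cutoff
in $\log|x|$ that equals one on $[L_--2J,L_++2J]$ and is supported in
$[L_--3J,L_++3J]$. Then subtract a multiple of a fixed bump function to make
the integral zero. The result is $H$. Since $J^2=N^{4/3}$, we obtain
\eqref{eq:cauchy}. Cauchy's estimate in $\sigma$ gives the $C^2$ bound.

\medskip
\noindent\emph{Step 2: The profile.}
Fix a smooth radial $\varphi$, supported in $\{1\le|a|\le2\}$, with
$\int\varphi=1$ and $\int|a|^2\varphi=0$. Fix $\varrho\in C_c^\infty(1,2)$
with $\int s\varrho\dd s=1$ and $\int s^2\varrho\dd s=\int s^3\varrho\dd s=0$.
Fix $g_2\in C_c^\infty(B_2)$ whose moments of order at most two vanish, except
that $\int a_1a_2g_2=1$. Define
\begin{gather*}
 g_0(a)=\delta^{-2}\varphi(a/\delta)-\delta^2\varphi(\delta a),\qquad
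 g_1(a)=H(-a_1/a_2)\varrho(a_2),\\
 g=g_0+\delta g_1+\frac{\sm(0)}{\eps r^4}\,g_2 .
\end{gather*}
The coefficient of $g_2$ is at most $\delta\eps$ in modulus. All moments of
$g_0$ of order at most two vanish. The substitution $x=-a_1/a_2$ shows that
the same holds for $g_1$, and that
\begin{equation*}
 \int\mathsf k_\zeta(a)g_1(a)\dd a=\int_\R\frac{H(x)}{\zeta-x}\dd x .
\end{equation*}

The kernel $\mathsf k_\zeta$ is even and homogeneous of degree zero. By
Lemma~\ref{lem:reference}, it satisfies $|\mathsf k_\zeta|\le E$ and
$|\nabla\mathsf k_\zeta(d)|\le E^3/|d|$ for $t\in\Sigma_n$. Since $g_0*g_0$ is
radial with integral zero, $F_{g_0}=0$. On $\supp g_1$ we have
$1\le|a|\le3E$. Therefore, in the cross term between $g_0$ and $g_1$, the
first part of $g_0$ may be replaced by the Dirac mass at $0$, with error
$E^C\delta$. The second part contributes at most $E^C\delta$, because
$\int g_1=0$. Consequently
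\begin{equation*}
 F_g(\zeta)=2\delta\int_\R\frac{H(x)}{\zeta-x}\dd x+O(E^C\delta^2).
\end{equation*}
Multiplying by $\eps^2r^4=\sfs/\delta$ and using \eqref{eq:cauchy} proves
\eqref{eq:stress}.
\end{proof}

\section{Moving microscopic packets and their realization}\label{sec:packets}

\subsection{Existence and dependence on the ambient field}

The packet $\nu=(n,l)$ has labels $a\in D=\overline{B_{3/\delta}}$, carries
the vorticity measure $\eps r^2g(a)\dd a$, and occupies the positions
\begin{equation}\label{eq:ansatz}
 X(t,a)=(\xi(t),0)+rB(t)\bigl(Y(t,a)+\delta^{-3}(0,1)\bigr),\qquad Y(0,a)=a .
\end{equation}
The shift by $\delta^{-3}$ separates it from its mirror image. We allow an
additional \emph{input} field $e$, defined on the tube
\begin{equation*}
 \cT_\nu=\bigl\{(t,X):\ |X-(\xi(t),0)|<|\xi(t)|/10\bigr\}.
\end{equation*}
The equation of motion is
\begin{equation}\label{eq:packet}
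 \dot X(a)=(v+e)(t,X(a))+\eps r^2\int\sK(X(a),X(a'))g(a')\dd a'.
\end{equation}
The packet generates the field $[f_\nu]$, where
\begin{equation*}
 f_\nu[e](t,\lambda)=\eps r^2\int\sG(\lambda,X(t,a))g(a)\dd a .
\end{equation*}
We observe it in the exterior region
\begin{equation*}
 \cD_\nu(t)=\bigl\{|\lambda|\le2:\
 \dist(\lambda,\pm\xi(t)+\Lat)\ge|\xi(t)|/4\bigr\}.
\end{equation*}

\begin{lemma}[Response of a packet]\label{lem:packet}
Let $n'\ge n$, and let $e$ be holomorphic on the part of $\cT_\nu$ over
$\Sigma_{n'}$, with $|e|\le r^2$. Then \eqref{eq:packet} has a unique
holomorphic solution on $\Sigma_{n'}$ with
\begin{equation}\label{eq:Y-close}
 \|Y(t)-\id\|_{C^{1,1/2}(D)}\le\eps\delta^{-C}.
\end{equation}
It is real if $e$ is real, and
$\|Y[e]-Y[e']\|_{C^{1,1/2}}\le r^{-1}\delta^{-C}\sup|e-e'|$. The function
$f_\nu$ is odd in $\lambda$. On $\cD_\nu(t)$,
\begin{equation}\label{eq:gain}
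 |f_\nu[e]|\le r^2,\qquad |f_\nu[e]-f_\nu[e']|\le r^2\sup|e-e'|.
\end{equation}
\end{lemma}

\begin{proof}
Put $X_\xi=(\xi,0)$. By \eqref{eq:K-split}, equation \eqref{eq:packet} is
equivalent to
\begin{align*}
 \dot Y={}&\eps B^{-1}\cW(B,Y)
 +\eps rB^{-1}\int\bigl(\sK^{\rm reg}(X,X')-K(X-\tilde X')\bigr)g(a')\dd a'\\
 &+r^{-1}B^{-1}\bigl(v(X)-v(X_\xi)-\nabla v(X_\xi)(X-X_\xi)\bigr)
 +r^{-1}B^{-1}e(t,X),
\end{align*}
where $X'=X(t,a')$. Consider the ball
$\|Y-\id\|_{C^{1,1/2}}<\delta^{15}$. By \eqref{eq:qc} and
Lemma~\ref{lem:self} with $\sL=\delta^{-5}$, the first term is holomorphic
there and bounded by $\eps\delta^{-C}$.

For all complex $|Y|,|Y'|\le4/\delta$ we have $|X-X_\xi|\le r\delta^{-C}$ and
\begin{equation}\label{eq:image}
 z(X-\tilde X'),\ -w(X-\tilde X')=2ir\delta^{-3}/b+O(rE/\delta).
\end{equation}
So the image kernel is holomorphic and at most $E^C\delta^3/r$. The fields
$v$ and $\sK^{\rm reg}$ are holomorphic and bounded by $E^C$ on the tube. By
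Cauchy's estimates, the other three terms are bounded in $C^{1,1/2}$ by
$\eps\delta^{-C}$, $r\delta^{-C}$ and $r^{-1}\delta^{-C}\sup|e|$ respectively.

Thus the right side is bounded by $\eps\delta^{-C}$ on the ball. By Cauchy's
estimate it is $1$-Lipschitz on the ball of half the radius, since $k_2$ is
large. Picard iteration gives the assertions about $Y$. Finally,
$\sG(\lambda,\cdot)$ and its gradient are at most $E^C$ near the packet when
$\lambda\in\cD_\nu(t)$. Since $\eps\delta^{-C}\le1$, this gives
\eqref{eq:gain}.
\end{proof}

\subsection{Realization of the multipoles}

\begin{proposition}[Packet realization]\label{prop:realization}
Let $t\in\Sigma_n$, and take zero input for the $M$ packets of level $n$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
 \item For each of them, $|f_\nu[0]|\le E^{2M+2}\sq$ on $\cD_\nu(t)$.
 \item If $|\lambda|\le2$ and
 $d=\dist(\lambda,\Lat)\ge4\max_l|\xi_l(t)|$, then
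 \begin{equation*}
  \Bigl|\sum_{l=1}^Mf_{(n,l)}[0](t,\lambda)
  -\sum_{k=1}^Mq_k(t)\phi_k(\lambda)\Bigr|\le E^{-1}\sq\,d^{-2M-3}.
 \end{equation*}
\end{enumerate}
\end{proposition}

\begin{proof}
Fix one packet. Write $x=X_1-\xi$, $y=X_2$ and
$\langle\Psi\rangle=\eps r^2\int\Psi(X(t,a))g(a)\dd a$. Put
\begin{equation*}
 \mu_0=\langle y\rangle,\qquad \mu_1=\langle xy\rangle,\qquad
 \mu_2=\langle y^2\rangle .
\end{equation*}
By Proposition~\ref{prop:profile}, $\mu_0(0)=\mu_2(0)=0$ and
$\mu_1(0)=\sm(0)$.

Call a term \emph{negligible} if it is $O(\delta^{1/2}\sfs)$. Terms bounded by
$E^C\delta\sfs$ or by $\eps^3r^4\delta^{-C}$ are negligible, because $k_1$ and
$k_2$ are large. In particular, if $|\Psi|\le E^C(|x|+|y|)^3$, then
$|\langle\Psi\rangle|\le\eps r^5\delta^{-C}=\eps^3r^4\delta^{-C}$ is
negligible.

\medskip
\noindent\emph{Step 1: Self-interaction.}
The integral in \eqref{eq:packet} contributes
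\begin{equation*}
 \eps^2r^4\iint\nabla\Psi(X)\cdot\sK(X,X')g(a)g(a')\dd a\dd a'
\end{equation*}
to $\frac{\mathrm d}{\mathrm dt}\langle\Psi\rangle$. We examine the three
parts of \eqref{eq:K-split} for $\Psi=y$, $xy$, $y^2$.

Since $\int g=0$, each kernel may be replaced by its oscillation in $a'$. The
part $\sK^{\rm reg}$ thus contributes at most $\eps^2r^5\delta^{-C}$, which is
negligible. For $\Psi=y$, the other two parts contribute zero. Indeed, the
second components of $K(X-X')$ and $K(X-\tilde X')$ are antisymmetric in
$(X,X')$.

Let $\Psi$ be quadratic. Then $|\nabla\Psi|\le E^Cr\delta^{-3}$. By
\eqref{eq:image}, the oscillation of $K(X-\tilde X')$ is at most
$E^C(r/\delta)(r\delta^{-3})^{-2}$. So the image contributes at most
$E^C\eps^2r^4\delta^2=E^C\delta\sfs$, which is negligible.

It remains to treat $K(X-X')$. Let $R_+$, $R_-$ and $R_0$ be its contributions
for $\Psi=(x+iy)^2$, $(x-iy)^2$ and $x^2+y^2$. Symmetrizing in $(a,a')$ gives
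$R_0=0$ and
\begin{equation*}
 R_-=\frac{\eps^2r^4}{2\pi i}\iint\frac{w(X-X')}{z(X-X')}\,
 g(a)g(a')\dd a\dd a' .
\end{equation*}
By \eqref{eq:qc} and \eqref{eq:Y-close}, replacing $Y$ by the identity changes
this by at most $\eps^3r^4\delta^{-C}$. Moreover,
\begin{equation*}
 \frac{w(Bd)}{z(Bd)}=1-2i\,b^{-2}\,\mathsf k_\zeta(d).
\end{equation*}
Using $\int g=0$ and \eqref{eq:stress}, we get, up to negligible terms,
\begin{equation*}
 R_-=-\frac{\eps^2r^4}{\pi b^2}F_g(\zeta)=-2i\dot\sm .
\end{equation*}
The solution is real, so $R_+(t)=\overline{R_-(\bar t)}=2i\dot\sm$ to the same
accuracy. The contribution for $\Psi=xy$ is $(R_+-R_-)/(4i)=\dot\sm$. The
contribution for $\Psi=y^2$ is $(2R_0-R_+-R_-)/4=0$.

\medskip
\noindent\emph{Step 2: Evolution of the moments.}
By \eqref{eq:axis}, the ambient field contributes $y-Sx$ to $\dot x$ up to
quadratic terms. It contributes $Sy-U''xy$ to $\dot y$ up to cubic terms.
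Hence, up to negligible terms,
\begin{equation*}
 \dot\mu_0=S\mu_0-U''\mu_1,\qquad
 \dot\mu_1=\mu_2+\dot\sm,\qquad
 \dot\mu_2=2S\mu_2 .
\end{equation*}
The last two equations give $|\mu_2|+|\mu_1-\sm|\le CE\delta^{1/2}\sfs$. The
first shows that $\xi\mu_0$ satisfies \eqref{eq:target-ode} with $\mu_1$ in
place of $\sm$, again up to a negligible term. That equation has bounded
coefficients. As $k_1\ge4M+8$, we obtain
\begin{equation}\label{eq:moments}
 |\xi\mu_0-\sfp|+|\mu_1-\sm|\le CE\delta^{1/2}\sfs\le E^{-2}\sq .
\end{equation}

\medskip
\noindent\emph{Step 3: The exterior field.}
Expand $\sG(\lambda,X)$ to second order at $X=(\xi,0)$. For
$\lambda\in\cD_\nu(t)$ this gives, up to a negligible term,
\begin{equation*}
 f_\nu[0]=\frac1\pi\Bigl(\partial_\mu Z(\lambda,\xi)\,\mu_0
 +\partial_\mu^2Z(\lambda,\xi)\,\mu_1\Bigr).
\end{equation*}
The right side is at most $C|\xi|^{-3}(|\xi\mu_0|+|\mu_1|)$. So (i) follows
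from \eqref{eq:target-bound} and \eqref{eq:moments}. For $\lambda$ as in (ii),
the right side equals
\begin{equation*}
 \sum_{k\ge1}2k\,\xi^{2k-2}\bigl(\xi\mu_0+(2k-1)\mu_1\bigr)\phi_k(\lambda).
\end{equation*}
Sum over the $M$ packets. By \eqref{eq:target-match} and \eqref{eq:moments},
the coefficient of $\phi_k$ is $q_k+O(E^{-2}\sq)$ for $k\le M$. By
\eqref{eq:phi} and \eqref{eq:target-bound}, the terms with $k>M$ add up to at
most
\begin{equation*}
 Cd^{-2M-3}E^{-(1-\eta)2M}E^{(1+\eta)(2M-2)}\sq
 \le Cd^{-2M-3}E^{-3/2}\sq .
\end{equation*}
Since $d\le\sqrt2$, this proves (ii).
\end{proof}

\section{Iteration and exact realization}\label{sec:iteration}

\subsection{Analytic approximation of the curves}

\begin{lemma}\label{lem:approx}
If $\beta$ is small enough and \eqref{eq:small-gevrey} holds, there are real
entire curves $\gamma_j^n$, with $\gamma_j^0\equiv a_j$, that converge to
$\gamma_j$ in $C^1([-T,T])$ and satisfy
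\begin{equation}\label{eq:approx}
 |\gamma_j^n-\gamma_j^{n-1}|+|\dot\gamma_j^n-\dot\gamma_j^{n-1}|
 \le E_n^{-1}\sq_n\qquad\text{on }\Sigma_n\quad(n\ge1).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\chi\in C_c^\infty(-1,1)$, Gevrey of order $3/2$, with $\chi=1$ on
$[-1/2,1/2]$. Put $f=\chi(\gamma_j-a_j)$ and $\rho=2(\kappa+4)$. For
$\beta\le1/(2\rho^2)$, Leibniz' rule gives
$\sup|f^{(k)}|\le C\beta\rho^{-2k}(k!)^2$ for all $k\ge0$. Write
$f(t)=\int e^{it\tau}\hat f(\tau)\dd\tau$. Since
$\inf_k(k!)^2x^{-2k}\le4e^{-x}$, we get
$|\hat f(\tau)|\le C\beta e^{-\rho\sqrt{|\tau|}}$. For $n\ge1$ let
\begin{equation*}
 \gamma_j^n(t)=a_j+\int_{|\tau|\le N_n^2}e^{it\tau}\hat f(\tau)\dd\tau .
\end{equation*}
On $\Sigma_n$ the exponential is at most $E_n^2$. For $n\ge2$, the left side
of \eqref{eq:approx} is therefore at most
$C\beta N_n^4E_n^2e^{-\rho N_{n-1}}\le E_n^{-\kappa-1}$. For $n=1$ it is at
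most $C\beta E_1^2$, and we take $\beta$ small depending on $N_0$.
\end{proof}

In particular, $\gamma_j^n$ stays close to $a_j$ on $\Sigma_n$. By
Lemma~\ref{lem:rank}, the map $q\mapsto(\sV(\gamma_j^n)q)_j$ has an inverse
bounded by $C_*$.

\subsection{The system with fictitious multipoles}

Suppose that the packets of levels $1,\dots,n$ have been constructed. Let
$I_n$ be their index set, and let $v_\nu$ be the ambient field used to design
packet $\nu$. Write $O_0[e]=[f_0[e]]$ and $O_\nu[e]=[f_\nu[e]]$.

We record the geometry. By Lemma~\ref{lem:reference}(i) and the choice of
$\eta$, the coordinates $z,w$ of a point of $\cU$, or of a tube $\cT_{\nu'}$
with $\nu'\ne\nu$, lie in $\cD_\nu(t)$. On $\cT_\nu$, their distance $d$ to
$\Lat$ is at least $|\xi_\nu|/2$. It also exceeds $4|\xi_{\nu'}|$ for every
packet $\nu'$ of a later level. Consequently,
\begin{equation}\label{eq:weights}
 |\sV|\le E_\nu^{2M+2},\qquad d^{-2M-3}\le E_\nu^{2M+4}
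 \qquad\text{on }\cT_\nu .
\end{equation}

Consider families $e=(e_0,(e_\nu)_{\nu\in I_n})$ of bounded holomorphic
fields. Here $e_0$ is defined on $\Sigma_n\times\cU$, and $e_\nu$ on the part
of $\cT_\nu$ over $\Sigma_n$. We use the norm
\begin{equation*}
 \|e\|=\max\Bigl\{\sup|e_0|,\ \max_\nu E_\nu^{-2M-5}\sup|e_\nu|\Bigr\}.
\end{equation*}
Call $e$ \emph{admissible} if $|e_0|\le1$ and $|e_\nu|\le r_\nu^2$ for all
$\nu$. For such $e$, put $P[e]=\sum_{\nu\in I_n}O_\nu[e_\nu]$. Define the
feedback $q[e]:\Sigma_n\to\C^M$ by
\begin{equation}\label{eq:feedback}
 \dot\gamma_j^n=\cA(Y_0[e_0])(a_j)+P[e](t,\gamma_j^n)+\sV(\gamma_j^n)q[e]
 \qquad(1\le j\le m).
\end{equation}
Then define a new family $\cM_n(e)$ by
\begin{equation}\label{eq:map}
\begin{aligned}
 \cM_n(e)_0&=P[e]+\sV q[e],\\
 \cM_n(e)_\nu&=\bar u+O_0[e_0]+\sum_{\nu'\ne\nu}O_{\nu'}[e_{\nu'}]
 +\sV q[e]-v_\nu .
\end{aligned}
\end{equation}
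At a fixed point, the core and all packets move in one velocity field. It is
the Biot--Savart field of the whole system plus the multipole field
$\sV q[e]$.

By Lemma~\ref{lem:core}, \eqref{eq:gain} and \eqref{eq:weights}, for
admissible $e,e'$,
\begin{equation}\label{eq:contraction}
 \sup|q[e]-q[e']|+\|\cM_n(e)-\cM_n(e')\|
 \le C_*\Bigl(T+\sum_\nu r_\nu^2E_\nu^{2M+5}\Bigr)\|e-e'\|
 \le\frac12\|e-e'\| .
\end{equation}
The last inequality holds for small $T$ and large $N_0$, uniformly in $n$.

\begin{proposition}[The Newton step]\label{prop:newton}
The packets can be constructed level by level so that, for every $n\ge0$, the
map $\cM_n$ has a real admissible fixed point $e^n$ with
\begin{equation}\label{eq:induction}
 |q[e^n]|\le\sq_{n+1}\quad\text{on }\Sigma_n,\qquad
 \|e^n-e^{n-1}\|\le\sq_{n+1}\quad(n\ge1).
\end{equation}
In the second inequality, $e^{n-1}$ is restricted to $\Sigma_n$ and given zero
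components at level $n$.
\end{proposition}

\begin{proof}
For $n=0$ there are no packets. By Lemma~\ref{lem:core}, $e^0=0$ is a fixed
point with $q[e^0]=0$. Let $n\ge1$, assume the result up to level $n-1$, and
write $E=E_n$ and $\sq=\sq_n$.

\medskip
\noindent\emph{Step 1: The new packets.}
Set
\begin{equation*}
 v=\bar u+O_0[e_0^{n-1}]+P[e^{n-1}],\qquad q=q[e^{n-1}].
\end{equation*}
For an old packet, $f_\nu$ is odd, holomorphic and bounded by $r_\nu^2$ on
$\{|\lambda|<|\xi_\nu|/2\}$. This disc contains
$\{|\lambda|<E^{-1+2\eta}\}$. By the Schwarz lemma,
$|f_\nu/\lambda|\le E_\nu^{-1}$ there. Likewise $|f_0/\lambda|\le C_*$. In
view of \eqref{eq:corner}, $(v,q)$ is an environment of level $n$, with $C_*$
independent of $n$. We use it to construct the $M$ packets of level $n$, and
we put $v_\nu=v$ for them.

\medskip
\noindent\emph{Step 2: The residual.}
Let $\tilde e$ be $e^{n-1}$ extended by zero as in the statement. Let
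$P^{\rm new}=\sum_lO_{(n,l)}[0]$. By Proposition~\ref{prop:realization}(ii)
and \eqref{eq:weights},
\begin{equation}\label{eq:replace}
 |P^{\rm new}-\sV q|\le
 \begin{cases}
  CE^{-1}\sq&\text{on }\cU,\\
  CE^{-1}\sq\,E_\nu^{2M+4}&\text{on }\cT_\nu,\ \nu\in I_{n-1}.
 \end{cases}
\end{equation}
Subtract \eqref{eq:feedback} at level $n-1$ from \eqref{eq:feedback} for
$\tilde e$ at level $n$. The terms containing $\cA$ cancel, leaving
\begin{align*}
 \sV(\gamma_j^n)q[\tilde e]={}&\dot\gamma_j^n-\dot\gamma_j^{n-1}
 -P[e^{n-1}](\gamma_j^n)+P[e^{n-1}](\gamma_j^{n-1})\\
 &+\sV(\gamma_j^{n-1})q-P^{\rm new}(\gamma_j^n).
\end{align*}
So \eqref{eq:approx} and \eqref{eq:replace} give
$|q[\tilde e]|\le CE^{-1}\sq$.

Since $e^{n-1}$ is a fixed point, the component of
$\cM_n(\tilde e)-\tilde e$ at the core or at an old packet is
$P^{\rm new}-\sV q+\sV q[\tilde e]$. At a new packet it is the sum of
$\sV q[\tilde e]$ and the fields of the other new packets. By
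Proposition~\ref{prop:realization}(i), the latter are at most
$CE^{2M+2}\sq$. Together with \eqref{eq:weights} and \eqref{eq:replace}, this
yields
\begin{equation*}
 \|\cM_n(\tilde e)-\tilde e\|\le CE^{-1}\sq .
\end{equation*}

\medskip
\noindent\emph{Step 3: Closure.}
By the choice of $\Lambda$, we have $\sq_{n+1}=E^{-1/2}\sq$. Suppose that
$\|e-\tilde e\|\le\sq_{n+1}$. The induction hypothesis gives
$|e_0|\le\sum_k\sq_k\le1$ and, for $\nu$ of level $n'$,
\begin{equation*}
 |e_\nu|\le E_{n'}^{2M+5}\sum_{k>n'}\sq_k\le r_{n'}^2 .
\end{equation*}
Thus this closed ball consists of admissible families. By
\eqref{eq:contraction} and Step~2, $\cM_n$ is a contraction of the ball. Its
fixed point $e^n$ satisfies
\begin{equation*}
 \|e^n-\tilde e\|+\sup|q[e^n]|\le CE^{-1}\sq\le\sq_{n+1}.
\end{equation*}
It is real by uniqueness.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
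Take $\omega_*$ from Proposition~\ref{prop:background}. The initial position
$X_\nu(0,\cdot)$ of a packet is a real affine map of determinant $r_\nu^2$. It
is not changed at later stages. Define
\begin{equation*}
 h=\sum_\nu\eps_\nu\,g_\nu\circ X_\nu(0,\cdot)^{-1}\qquad\text{on }Q .
\end{equation*}
The terms have disjoint supports in $Q\cap B_{1/E_\nu}(0)$. Their $W^{2,1}$
and $L^\infty$ norms are at most $\eps_\nu\delta_\nu^{-C}\le E_\nu^{-1}$. So
$h$ has the required size and support if $N_0$ is large depending on
$\alpha$. This does not affect $T$.

Now restrict to real $t\in[-T,T]$. By \eqref{eq:induction} and
Lemmas~\ref{lem:core} and~\ref{lem:packet}, the inputs $e_0^n,e_\nu^n$
converge uniformly, and the corresponding maps converge in $C^{1,1/2}$. Call
the limits $e_0,e_\nu$ and $Y_0,X_\nu$. The feedback $q[e^n]$ tends to zero.
The sums in \eqref{eq:map} converge uniformly in $n$, by \eqref{eq:gain}.

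Let
\begin{equation*}
 \varpi_t=Y_0(t)_\#(g_*\dd a)
 +\sum_\nu X_\nu(t)_\#(\eps_\nu r_\nu^2g_\nu\dd a).
\end{equation*}
The pieces have disjoint supports in $Q$. By \eqref{eq:Y-close} and
Lemma~\ref{lem:core}, their densities are uniformly bounded. Hence
$u=\bar u+\int\sK(\cdot,x')\dd\varpi_t(x')$ is the velocity of the bounded
vorticity $-1+\varpi_t$. It is log-Lipschitz and has a unique
measure-preserving flow $\Phi$, which preserves $Q$.

Passing to the limit in \eqref{eq:core}, \eqref{eq:packet} and \eqref{eq:map}
gives $\dot Y_0=u(t,Y_0)$ and $\dot X_\nu=u(t,X_\nu)$. Therefore
$\varpi_t=\Phi(t)_\#\varpi_0$. Thus $-1+\varpi_t$ is transported by its own
velocity, and is the Yudovich solution with datum $\omega_*+h$.

Finally, \eqref{eq:feedback} and \eqref{eq:core} give in the limit
\begin{equation*}
 \dot\gamma_j=\cA(Y_0)(a_j)+e_0(t,\gamma_j),\qquad
 \dot Y_0(t,a_j)=\cA(Y_0)(a_j)+e_0\bigl(t,Y_0(t,a_j)\bigr).
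\end{equation*}
Both curves start at $a_j$, and $e_0$ is locally Lipschitz in space. Hence
$\gamma_j(t)=Y_0(t,a_j)=\Phi(t,a_j)$ for $|t|\le T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Translate the coordinates so that no $\gamma_j(0)$ lies on a line $x_1\in\Z$
or $x_2\in\Z$, and no two of these points are related by the maps
$x\mapsto(\pm x_1,\pm x_2)$. This excludes only a null set of translations.
Reflect each curve so that it starts in $Q$. The new initial points $a_j$ are
distinct.

Apply Theorem~\ref{thm:local} with $\alpha=1$. For large $A$, the reflected
curves $t\mapsto\gamma_j(t/A)$ satisfy \eqref{eq:small-gevrey}. They are thus
particle paths of an odd solution $\omega$ for $|t|\le T$. The flow of an odd
solution commutes with the reflections. So the solution $A\omega(At,x)$ has
the original curves as particle paths for $|t|\le T/A$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:whole}]
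Let $T$ and $\beta$ be given by Theorem~\ref{thm:local} for the single point
$a=(1/2,1/2)$ and a perturbation of size $1$. Choose $0<A\le\alpha/2$ with
$AI\subset[-T,T]$. Since $s<2$, the curve
$t\mapsto a+(\gamma(t/A)-\gamma(0))/L$ satisfies \eqref{eq:small-gevrey} for
large $L$. Let $\omega$ realize it. Then a translate of $A\omega(At,x/L)$ has
$\gamma|_I$ as a particle path.
\end{proof}

\appendix

\section{Necessity of the Gevrey hypothesis}

The following estimate is not used above. It shows that the class of curves in
Theorem~\ref{thm:main} cannot be enlarged. As in \cite{Gamblin}, each time
derivative costs a small amount of H\"older regularity. We keep track of the
cost directly in the Biot--Savart integral.

\begin{proposition}\label{prop:gevrey}
Every Yudovich solution on $\T^2$ satisfies
$|\partial_t^k\Phi|\le(C\|\omega_0\|_{L^\infty})^k(k!)^2$ for all $k\ge1$,
with $C$ absolute.
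\end{proposition}

\begin{proof}
The flows of mollified data converge locally uniformly to $\Phi$
\cite[Chapter~8]{MB}. By this, scaling and relabeling, it suffices to treat
$t=0$ for smooth data with $|\omega_0|\le1$. Let $|x|$ denote the distance to
$0$ on $\T^2$. The periodic kernel $K_\T$ satisfies
$|\nabla^jK_\T(x)|\le C^{j+1}j!\,|x|^{-1-j}$.

Let $X_k(a)$ and $K_k(a,b)$ be the $k$th Taylor coefficients at $t=0$ of
$\Phi(t,a)$ and of $K_\T(\Phi(t,a)-\Phi(t,b))$. Then
\begin{equation}\label{eq:recursion}
 (k+1)X_{k+1}(a)=\int K_k(a,b)\omega_0(b)\dd b .
\end{equation}
Fix an integer $p\ge2$ and put $\varrho(d)=(2/d)^{1/p}$. For $1\le k\le p/2$,
let $x_k$ be the least constant such that
$|X_k(a)-X_k(b)|\le x_k\,d\,\varrho(d)^k$ whenever $d=|a-b|>0$. Set
$x(t)=\sum x_kt^k$, and let $c_k$ be the coefficient of $t^k$ in
$C_1(1-C_1x(t))^{-3}$, with $C_1$ a large absolute constant. It involves only
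$x_1,\dots,x_k$. Expanding $K_\T$ about $a-b$ gives
\begin{equation}\label{eq:near}
 |K_k(a,b)|\le c_k\,|a-b|^{-1}\varrho(|a-b|)^k .
\end{equation}

Now let $d=|a-a'|$ and $|a-b|\ge2d$. Interpolate linearly between
$\Phi(t,a')$ and $\Phi(t,a)$, and expand $\nabla K_\T$ in the same way. Since
$\varrho$ is decreasing,
\begin{equation}\label{eq:far}
 |K_k(a,b)-K_k(a',b)|\le c_k\,d\,|a-b|^{-2}\varrho(d)^k .
\end{equation}
For $k<p/2$, the integral of \eqref{eq:near} over $|a-b|<3d$ is at most
$Cc_kd\varrho(d)^k$. The integral of \eqref{eq:far} over $|a-b|\ge2d$ is at
most $Cc_kd\varrho(d)^k\log(2/d)$, and $\log(2/d)\le p\varrho(d)$. Hence
\eqref{eq:recursion} gives $(k+1)x_{k+1}\le Cpc_k$ whenever $k+1\le p/2$.

Thus $x$ is majorized coefficientwise by the solution of
$y'=CC_1p(1-C_1y)^{-3}$ with $y(0)=0$. This solution is a fixed holomorphic
function of $pt$ near $0$. So $c_k\le C^{k+1}p^k$. Take $p=2k+2$. Then
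\eqref{eq:recursion} and \eqref{eq:near} give
$|X_{k+1}|\le(C(k+1))^{k+1}$. Since $\partial_t^k\Phi(0,\cdot)=k!X_k$ and
$k^k\le e^kk!$, the proposition follows.
\end{proof}

\end{document}
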